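\documentclass[a4paper,10pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[The weighted Duffin--Schaeffer theorem]{The weighted Duffin--Schaeffer theorem with an optimal error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Duffin--Schaeffer conjecture, now a theorem of Koukoulopoulos and Maynard, concerns the coprime solutions $(a,n)$ of $|nx-a|<\psi(n)$. For almost all $x$, the number of solutions with $n\le N$ is known to be $\Psi+O(\Psi^{1/2+\varepsilon})$, where $\Psi$ is its expected value. We count the solutions with arbitrary bounded weights $w_n$ and obtain the error term $V^{1/2}(\log\Psi)^{2+\varepsilon}$, where $V$ is essentially the expected sum of the squared weights. We show that the exponent $2$ is best possible. Already for $w_n=1$ this improves the result of Koukoulopoulos, Maynard and Yang. In this special case we show that no exponent below $3/2$ is admissible, so that the law of the iterated logarithm fails.
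\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\psi:\mathbb{N}\to[0,1/2]$ be a function, let $\T=\mathbb{R}/\mathbb{Z}$, and put
$$
\cE_n=\bigcup_{\substack{1\le a\le n,\\ (a,n)=1}}\left(\frac{a-\psi(n)}{n},\frac{a+\psi(n)}{n}\right)\subset\T .
$$
This set has Lebesgue measure $\lambda_n=2\psi(n)\varphi(n)/n$. We write $\Psi(N)=\sum_{n\le N}\lambda_n$. Duffin and Schaeffer \cite{ds} conjectured that almost every $x$ lies in infinitely many $\cE_n$ whenever $\Psi(N)\to\infty$. (By \cite{pv}, the restriction $\psi\le1/2$ is no loss of generality for this question.) Below, $\ln$ is the natural logarithm, and $\log x$ stands for $\max(1,\ln x)$.

Following \cite{hpv,bhhv}, Aistleitner, Lachmann, Munsch, Technau and Zafeiropoulos \cite{almtz} established the conjecture under the hypothesis $\sum\lambda_n(\log n)^{-\varepsilon}=\infty$. Koukoulopoulos and Maynard \cite{km} proved it in full. Attention then turned to the number of $n\le N$ with $x\in\cE_n$. Aistleitner, Borda and Hauke \cite{abh} showed that it is almost everywhere asymptotic to $\Psi(N)$, and their error term was reduced in \cite{hvw}. Koukoulopoulos, Maynard and Yang \cite{kmy} obtained the error term $O(\Psi(N)^{1/2+\varepsilon})$ from the variance bound $O(\Psi(N)^{1+\varepsilon})$. These are the sharpest estimates in the literature; see \cite{vaz} for a second proof and \cite{hm} for a recent discussion. The exponent $1/2$ cannot be lowered, and the remaining question is what should replace the factor $\Psi(N)^{\varepsilon}$.

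We answer this question for the general problem in which the solutions are counted with weights. For complex numbers $w_1,w_2,\dots$ let
$$
E(x,N)=\sum_{n\le N}w_n\big(\one_{\cE_n}(x)-\lambda_n\big),\qquad V(N)=1+\sum_{n\le N}|w_n|^2\lambda_n .
$$

\begin{thm}\label{th1}
Let $\psi:\mathbb{N}\to[0,1/2]$ satisfy $\Psi(N)\to\infty$, let $w_n\in\mathbb{C}$ be arbitrary, and let $\varepsilon>0$. Then for almost all $x$
\begin{equation}\label{main}
E(x,N)=O\Big(V(N)^{1/2}(\log V(N))^{1/2+\varepsilon}(\log\Psi(N))^{3/2+\varepsilon}\Big).
\end{equation}
In particular, for bounded weights $E(x,N)=O\big(V(N)^{1/2}(\log\Psi(N))^{2+\varepsilon}\big)$. Moreover, $E(x,N)$ converges almost everywhere as $N\to\infty$ if
\begin{equation}\label{weyl}
\sum_{n=1}^\infty|w_n|^2\lambda_n(\log\Psi(n))^{3+\varepsilon}<\infty .
\end{equation}
\end{thm}

For $w_n=1$ the number of solutions is thus $\Psi+O(\Psi^{1/2}(\log\Psi)^{2+\varepsilon})$. This contains the almost-everywhere results quoted above, none of which is used in the proof. Our second theorem shows that the logarithms are really there.

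\begin{thm}\label{th2}
{\rm(i)} There are a function $\psi:\mathbb{N}\to[0,1/2]$ with $\Psi(N)\to\infty$ and weights $0\le w_n\le1$ such that for almost all $x$
$$
|E(x,N)|\gg V(N)^{1/2}\,\frac{(\log\Psi(N))^{2}}{(\log\log\Psi(N))^{10}}\qquad\text{for infinitely many }N .
$$
{\rm(ii)} There is a function $\psi:\mathbb{N}\to[0,1/2]$ with $\Psi(N)\to\infty$ such that, with $w_n=1$, for almost all $x$
$$
|E(x,N)|\gg\Psi(N)^{1/2}\,\frac{(\log\Psi(N))^{3/2}}{(\log\log\Psi(N))^{10}}\qquad\text{for infinitely many }N .
$$
\end{thm}

By part (i), neither of the logarithmic exponents $1/2$ and $3/2$ in \eqref{main} can be lowered. The same holds for the exponent $3$ in \eqref{weyl}, because \eqref{main} is deduced from that criterion by Kronecker's lemma.

By part (ii), the optimal exponent of $\log\Psi$ in the special case $w_n=1$ lies between $3/2$ and $2$. We have not determined it. The value $3/2$ is what the G\'al--Koksma lemma \cite[Lemma 1.5]{harman} gives for pairwise independent events (for the optimality of that lemma in the abstract setting see \cite{lee}). We can reach this value after a generic downscaling of $\psi$, in the spirit of \cite{bhhv,almtz}.

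\begin{thm}\label{th3}
Let $\psi:\mathbb{N}\to[0,1/2]$ satisfy $\Psi(N)\to\infty$. For $0<s<1$ put $\psi_s(n)=2^{-sh}\psi(n)$ when $2^h\le1+\Psi(n)<2^{h+1}$. Define $\Psi_s$ and $E_s$ with $\psi_s$ in place of $\psi$ and with $w_n=1$. Then for almost all pairs $(s,x)$ and every $\varepsilon>0$
$$
E_s(x,N)=O\big(\Psi_s(N)^{1/2}(\log\Psi_s(N))^{3/2+\varepsilon}\big).
$$
\end{thm}

\section{Proof of Theorem \ref{th1}}

Implied constants are absolute unless stated otherwise. We write $e(y)=e^{2\pi iy}$, and $c_n(k)=\sum_{d\mid(n,k)}d\mu(n/d)$ is the Ramanujan sum. Put $\delta_n=\psi(n)/n$. For a finite set $\cN$, Parseval's identity gives
\begin{equation}\label{pars}
\begin{split}
v(\cN,w)&:=\int_\T\Big|\sum_{n\in\cN}w_n\big(\one_{\cE_n}(x)-\lambda_n\big)\Big|^2dx\\
&=\frac{2}{\pi^2}\sum_{k=1}^\infty\frac1{k^2}\Big|\sum_{n\in\cN}w_nc_n(k)\sin(2\pi k\delta_n)\Big|^2 .
\end{split}
\end{equation}
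Our aim is to prove that
\begin{equation}\label{var}
v(\cN,w)\ll(\log\Psi)(\log\log\Psi)^8\sum_{n\in\cN}|w_n|^2\lambda_n\qquad\text{whenever}\quad\sum_{n\in\cN}\lambda_n\le\Psi .
\end{equation}

In the lemmas all sequences are finitely supported, and we set
$$
\|w\|^2=\sum_n\varphi(n)|w_n|^2,\qquad\Phi(w)=\sum_{n:\,w_n\ne0}\varphi(n).
$$
For $\Re z<0$ we have
\begin{equation}\label{dir}
\sum_{k=1}^\infty c_m(k)c_n(k)k^{z-1}=\zeta(1-z)\kappa_z(m,n),
\end{equation}
where
$$
\kappa_z(m,n)=\sum_{d\mid m}\sum_{d'\mid n}\mu(m/d)\mu(n/d')\,dd'\,\mathrm{lcm}(d,d')^{z-1}.
$$
The kernel $\kappa_z$ is a product of local factors. We have $\kappa_z(1,1)=1$, and for $0\le u<v$
\begin{equation}\label{loc}
\kappa_z(p^v,p^v)=p^{v(1+z)}\Big(1-\frac2p+\frac1{p^{1+z}}\Big),\qquad
\kappa_z(p^u,p^v)=\varphi(p^u)p^{vz}(1-p^{-z}).
\end{equation}
So $\kappa_0(m,n)=\varphi(n)\one_{m=n}$, and $\kappa_\sigma(m,n)\ge0$ for $\sigma>0$.

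\begin{lemma}\label{l1}
Let $\Phi\ge\Phi(w)$, $0<K\le\Phi$ and $0<\sigma\le1/2$. Then
\begin{align}
\sum_{K\le k\le\Phi}\frac1k\Big|\sum_nw_nc_n(k)\Big|^2&\ll\log(\Phi/K)\,\|w\|^2,\label{ls}\\
\sum_{m,n}\kappa_\sigma(m,n)|w_mw_n|&\ll\Phi^\sigma\|w\|^2.\label{hls}
\end{align}
\end{lemma}

This will handle the terms of \eqref{pars} in which $k\delta_n$ is not large. For the other terms we need three more lemmas, which share the following notation. Let $M$ be sufficiently large, and let
$$
\sigma=1/M,\qquad(\log M)^4\le\log T\le M .
$$
An integer is called \emph{smooth} if all its prime factors are at most $e^M$, and \emph{rough} if they all exceed $e^M$. Fix a $C^\infty$ function $\omega$ which is supported in $[1/2,3]$ and equals $1$ on $[1,2]$. Let $b_n\in[-T,T]$ be arbitrary, and put
$$
h_n(x)=w_n\,\omega(x)\,e(b_nx).
$$

\begin{lemma}\label{l2}
If $\beta,\beta'\ge0$ are supported on rough numbers, then
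$$
\sum_{r,r'}\beta_r\beta'_{r'}\sup_{t\in\mathbb{R}}|\kappa_{\sigma+it}(r,r')|\ll\big(\Phi(\beta)\Phi(\beta')\big)^{\sigma/2}\|\beta\|\|\beta'\| .
$$
\end{lemma}

\begin{lemma}\label{l3}
If $w$ is supported on at most $2^{M^3+1}$ smooth numbers, then for all $y>0$
$$
\sum_{k\ \mathrm{smooth}}\frac1k\Big|\sum_nc_n(k)h_n(k/y)\Big|^2\ll TM^{-100}\|w\|^2 .
$$
\end{lemma}

\begin{lemma}\label{l4}
If $K\ge1$ and $\Phi(w)\le Ke^M$, then
$$
\frac1K\sum_{k=1}^\infty\Big|\sum_nc_n(k)h_n(k/K)\Big|^2\ll TM^{-10}\|w\|^2 .
$$
\end{lemma}

Lemmas \ref{l2} and \ref{l3} serve only to prove Lemma \ref{l4}. The step at a single prime in the proof of Lemma \ref{l2} is modelled on the concentration arguments of \cite{gw,hvw}. The use of random Euler products for sums of GCD type comes from \cite{abs,lr}.

\begin{proof}[Proof of Lemma \ref{l1}]
We may assume that $w\ge0$. Let $F(k)=\sum_nw_nc_n(k)$ and
$$
R(\tau)=\tau\sum_{k\ne0}F(k)^2e^{-\pi\tau^2k^2}\qquad(\tau>0).
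$$
By Poisson summation,
$$
R(\tau)+\tau F(0)^2=\sum_{a/m,\;b/n}w_mw_n\sum_{l\in\mathbb{Z}}e^{-\pi(a/m-b/n+l)^2/\tau^2},
$$
where $a/m$ and $b/n$ run through the reduced fractions in $[0,1)$. The right-hand side is at least $\|w\|^2$, and it tends to this value exponentially fast as $\tau\to0$. Since $F(0)^2\le\Phi\|w\|^2$, we get
\begin{equation}\label{Rlow}
R(\tau)\ge(1-\tau\Phi)\|w\|^2 .
\end{equation}
Put $B_z=\sum_{m,n}\kappa_z(m,n)w_mw_n$ and $\gamma(z)=\pi^{(z-1)/2}\Gamma((1-z)/2)$. By \eqref{dir}, the integral $\int_0^\infty R(\tau)\tau^{-z-1}d\tau$ equals $\gamma(z)\zeta(1-z)B_z$ for $\Re z<0$. It also equals
$$
\int_0^1\big(R(\tau)-\|w\|^2\big)\tau^{-z-1}d\tau-\frac{\|w\|^2}{z}+\int_1^\infty R(\tau)\tau^{-z-1}d\tau,
$$
which is meromorphic for $\Re z<1$. Taking $z=\sigma$ we find that
\begin{equation}\label{key}
\int_0^\infty\big(R(\tau)-\|w\|^2\big)\tau^{-\sigma-1}d\tau=\gamma(\sigma)\zeta(1-\sigma)B_\sigma .
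\end{equation}
Now $\zeta(1-\sigma)$ is negative. Using \eqref{Rlow} for $\tau\le1/\Phi$, we therefore obtain
$$
\int_{1/\Phi}^\infty R(\tau)\tau^{-\sigma-1}d\tau+\gamma(\sigma)|\zeta(1-\sigma)|B_\sigma\le\Big(\frac1\sigma+\frac1{1-\sigma}\Big)\Phi^\sigma\|w\|^2 .
$$
Both terms on the left are non-negative. As $\gamma(\sigma)|\zeta(1-\sigma)|\gg1/\sigma$, this proves \eqref{hls}. The integral is $\gg\sum_{k\le\Phi}F(k)^2k^{\sigma-1}$, as one sees by integrating the $k$-th term over $[1/k,2/k]$. The choice $\sigma=1/(2\log(\Phi/K))$ now gives \eqref{ls}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
Let $p>e^M$ and $\theta=p^{-(1-\sigma)/2}$. By \eqref{loc},
\begin{equation}\label{norml}
\frac{\kappa_\sigma(p^u,p^v)}{(\varphi(p^u)\varphi(p^v))^{(1+\sigma)/2}}\quad\text{is}\quad
\begin{cases}1+O(1/p)&\text{if }u=v,\\ \text{at most }2\theta^{|u-v|}&\text{if }u\ne v.\end{cases}
\end{equation}
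To \emph{enlarge} this local factor means to multiply its entries with $u\ne v$ by $1+4p^{-\sigma}$. The enlarged factor majorizes $|\kappa_{\sigma+it}(p^u,p^v)|$ for all $t$, because $p^{-\sigma}\le1/2$. By \eqref{norml} and diagonal dominance, both the original and the enlarged factor are positive semidefinite. So is every kernel which is a product of such factors.

Let $Q$ be the quadratic form on rough numbers obtained from $\kappa_\sigma$ by enlarging finitely many local factors. Let $A$ be the least constant such that $Q(\beta)\le A\Phi(\beta)^\sigma\|\beta\|^2$ for all $\beta\ge0$. By the Cauchy--Schwarz inequality it is enough to show that $A\ll1$. If no factor is enlarged, this is \eqref{hls}. Since $\sum_{p>e^M}p^{-1-\sigma}\ll1$, it remains to show that enlarging the factor at one more prime $p$ multiplies $A$ by at most $1+O(p^{-1-\sigma})$.

Write $Q=Q_0+Q_1$, where $Q_0$ comes from the pairs with equal $p$-adic valuation. The new form is
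$$
(1-p^{-\sigma})Q+p^{-\sigma}(Q_0+5Q_1).
$$
Let $\beta^{(u)}_r=\beta_{p^ur}\one_{p\nmid r}$ and
$$
\alpha_u=\frac{\varphi(p^u)}{1+\sigma}\left(\frac{\|\beta^{(u)}\|^2}{\|\beta\|^2}+\sigma\frac{\Phi(\beta^{(u)})}{\Phi(\beta)}\right),\qquad\text{so that}\quad\sum_u\alpha_u=1 .
$$
The inequality of arithmetic and geometric means gives
$$
\varphi(p^u)^{1+\sigma}Q(\beta^{(u)})\le A\Phi(\beta)^\sigma\|\beta\|^2\alpha_u^{1+\sigma}.
$$
By \eqref{norml} and Cauchy--Schwarz, $(Q_0+5Q_1)(\beta)$ is therefore at most $A\Phi(\beta)^\sigma\|\beta\|^2$ times
\begin{equation}\label{twopt}
O(1/p)+\sum_u\alpha_u^{1+\sigma}+10\sum_{u\ne v}\theta^{|u-v|}(\alpha_u\alpha_v)^{(1+\sigma)/2}.
\end{equation}
Put $\eta=1-\max_u\alpha_u$. The first sum is at most $1-\eta+\eta\min(\eta,1/2)^\sigma$, and the second is $O(\theta\eta^{(1+\sigma)/2})$. So for $\eta>0$ the last two terms of \eqref{twopt} add up to at most
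$$
1+\eta\Big(O\big((p\eta)^{-(1-\sigma)/2}\big)-1+\min(\eta,1/2)^\sigma\Big).
$$
If $\eta>p^{-1/2}$, the bracket is at most $O(p^{-1/8})-\sigma/2<0$. If $\eta\le p^{-1/2}$, then $\eta^\sigma<2/3$, so the bracket is negative unless $\eta\ll1/p$. In that last case $\theta\eta^{(1+\sigma)/2}\ll1/p$. Thus \eqref{twopt} is always at most $1+O(1/p)$, as required.
\end{proof}

In the next two proofs $p$ denotes a prime not exceeding $e^M$, so $\sum_p1/p\ll\log M$. Let $\chi(p)$ be independent random variables, uniformly distributed on the unit circle. Extend $\chi$ completely multiplicatively to quotients of smooth numbers, and let $\|\cdot\|_q$ be the $L^q$ norm with respect to $\chi$. We use the standard bounds
\begin{equation}\label{khin}
\E\exp\Big(\Re\sum_pa_p\chi(p)\Big)\le\exp\Big(\sum_p|a_p|^2\Big),\qquad
\Big\|\sum_pa_p\chi(p)\Big\|_q^2\ll q\sum_p|a_p|^2 .
\end{equation}
We also use Talagrand's concentration inequality \cite[Theorem 2.1.13]{tao}. It implies that a convex function $f$ of the vector $(\chi(p))_p$, with Lipschitz constant $\Lambda$ in the Euclidean norm, satisfies $\|f-\E f\|_q\ll\sqrt q\,\Lambda$ for all $q\ge1$.

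\begin{proof}[Proof of Lemma \ref{l3}]
Let $Z=\prod_p(1-\chi(p)/\sqrt p)^{-1}$ and $X=2\Im\ln Z$, so that $Z/\overline Z=e^{iX}$. For smooth $n$ we have
$$
\sum_{k\ \mathrm{smooth}}\frac{c_n(k)\chi(k)}{\sqrt k}=Z\sqrt n\,\chi(n)\prod_{p\mid n}\Big(1-\frac{\overline{\chi(p)}}{\sqrt p}\Big)=e^{iX}\phi_n,
$$
where
$$
\phi_n=\sqrt n\,\chi(n)\prod_{p\nmid n}\Big(1-\frac{\overline{\chi(p)}}{\sqrt p}\Big)^{-1}=\sum_{\substack{l\ \mathrm{smooth},\\(l,n)=1}}\sqrt{n/l}\;\chi(n/l).
$$
The $\phi_n$ are orthogonal. By Mertens' theorem, $\|\phi_n\|_2^2\asymp M\varphi(n)$ and $\|\phi_n\|_4\ll M\|\phi_n\|_2$. Hence every linear combination $g$ of at most $2^{M^3+1}$ of them satisfies $\|g\|_4\le e^{M^3}\|g\|_2$. By H\"older's inequality this gives
\begin{equation}\label{rev}
\|g\|_s\ll\|g\|_2,\qquad\text{where}\quad\frac1s=\frac12-\frac1{2M^3}.
\end{equation}

By Fourier inversion and Plancherel's theorem we can write $h_n(x)=\int_{\mathbb{R}}\Omega_n(t)x^{it}dt$, where $\int(1+t^2/T^2)|\Omega_n(t)|^2dt\ll|w_n|^2$. Put $\chi_t(p)=\chi(p)p^{it}$; this has the same distribution as $\chi$. The sum to be estimated is $\|F\|_2^2$, where
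$$
F=\int_{\mathbb{R}}y^{-it}e^{iX(\chi_t)}g_t\,dt,\qquad g_t=\sum_n\Omega_n(t)\phi_n(\chi_t).
$$
Let $A=\lceil C_1\log M\rceil$ with a large constant $C_1$. Define $F_1$ like $F$, but with $e^{iX}$ replaced by $P=\sum_{j<A}(iX)^j/j!$.

For rational $k$, the coefficient of $\chi(k)$ in $F_1$ is $\sum_n\widehat{P\phi_n}(k)h_n(k/y)$. Up to a constant factor, it is majorized by the corresponding coefficient of $P^+g^+$, where
$$
P^+=\sum_{j<A}\frac{(2\Re\ln Z)^j}{j!},\qquad g^+=\sum_n|w_n|\phi_n .
$$
By \eqref{khin} we have $\|2\Re\ln Z\|_{2AM^3}\le M^2$. Together with \eqref{rev} this yields
$$
\|F_1\|_2\ll\|P^+\|_{2M^3}\|g^+\|_s\le\exp\big(O((\log M)^2)\big)\|w\| .
$$
This is acceptable, since $\log T\ge(\log M)^4$.

To treat $F-F_1$, let $\varpi$ be the probability measure $(\pi T)^{-1}(1+t^2/T^2)^{-1}dt$, for which $\int x^{it}d\varpi=e^{-T|\ln x|}$. Let $Y(\chi)$ be the norm of $t\mapsto X(\chi_t)$ in $L^{2A}(\varpi)$. Since $|e^{iX}-P|\le|X|^A/A!$, we have
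$$
|F-F_1|^2\le\frac{\pi T\,Y^{2A}}{A!^2}\int_{\mathbb{R}}(1+t^2/T^2)|g_t|^2dt .
$$
We apply H\"older's inequality with exponents $M^3$ and $s/2$, followed by Minkowski's inequality and \eqref{rev}. This gives
\begin{equation}\label{rem}
\|F-F_1\|_2^2\ll TM\,\frac{\|Y\|_{2AM^3}^{2A}}{A!^2}\,\|w\|^2 .
\end{equation}
We have $Y\le2Y_1+2Y_2+O(\log M)$. Here $Y_1$ and $Y_2$ are the $L^{2A}(\varpi)$ norms of $\sum\chi(p)p^{it-1/2}$, summed over $p\le T^{1/A}$ and over $p>T^{1/A}$, respectively.

The $A$-th power of the first sum is $\sum_{n\le T}a_nn^{it}$ with $\sum|a_n|^2\le A!(\sum_p1/p)^A$. Since $T|\ln(n/n')|\ge|n-n'|$ for $n,n'\le T$, its mean square is $\ll\sum|a_n|^2$. Hence $Y_1\ll\sqrt{A\log M}$ for every $\chi$.

By \eqref{khin} we also have $\E Y_2\ll\sqrt{A\log M}$. Suppose that $\sum|a_p|^2=1$, and let $D(t)=\sum_{p>T^{1/A}}a_pp^{it-1/2}$. Then $|D(t)|^2\ll\log M$, and
$$
\int|D|^2d\varpi\le\sum_p|a_p|^2\sum_{n>T^{1/A}}\frac{e^{-T|\ln(n/p)|}}{n}\ll T^{-1/A}.
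$$
So the convex function $Y_2$ has Lipschitz constant $\ll\sqrt{\log M}\,T^{-1/(2A^2)}\le M^{-2}$. By Talagrand's inequality, $\|Y_2-\E Y_2\|_{2AM^3}\ll1$.

Altogether $\|Y\|_{2AM^3}\ll\sqrt{A\log M}$, with a constant independent of $C_1$ once $M$ is large. Thus \eqref{rem} is $\ll TM(C/C_1)^A\|w\|^2$ with an absolute constant $C$. The choice $C_1=\max(eC,101)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l4}]
Let $H_{m,n}(z)=\int_0^\infty h_m(x)\overline{h_n(x)}x^{-z}dx$. By Mellin inversion and \eqref{dir}, the quantity to be estimated is
$$
\frac1{2\pi i}\int_{\Re z=-1}\zeta(1-z)K^{-z}\sum_{m,n}\kappa_z(m,n)H_{m,n}(z)\,dz .
$$
We move the contour to the line $z=\sigma+it$. The pole at $z=0$ contributes $O(\|w\|^2)$, which is acceptable. On the new line
\begin{equation}\label{line}
\zeta(1-z)\ll M(1+|t|/T)^\sigma,\qquad H_{m,n}(z)\ll|w_mw_n|(1+|t|/T)^{-2}.
\end{equation}
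The first bound follows from $\zeta(1-z)\ll\sigma^{-1}(2+|t|)^\sigma$ and $T\le e^M$. The second follows by integrating by parts twice.

Write $n=n_0n_1$ with $n_0$ smooth and $n_1$ rough. A \emph{cell} is a non-empty set of the form
$$
\cC=\{n:\ w_n\ne0,\ n_1=r,\ 2^j\le n_0<2^{j+1}\}.
$$
Its \emph{type} is $(j,l)$, where $2^l\le\#\cC<2^{l+1}$. We put $\beta^2=\sum_{n\in\cC}\varphi(n_0)|w_n|^2$. Let $\cC'$ be a second cell, with data $r',j',l',\beta'$, and set $\Delta=2^{\sigma(j+l+j'+l')/2}$ and
$$
J(\cC,\cC')=\int_{\mathbb{R}}\Big|\zeta(1-z)\sum_{m\in\cC,\;n\in\cC'}\kappa_z(m_0,n_0)H_{m,n}(z)\Big|\,dt .
$$
We claim that
\begin{align}
J(\cC,\cC')&\ll T\Delta\beta\beta'\,e^{O(M\log M)}\,2^{-\sigma(l+l')/4-\sigma|j-j'|}&&\text{always},\label{Ja}\\
J(\cC,\cC')&\ll T\Delta\beta\beta'\,M^{-20}&&\text{if }l,l'\le M^3.\label{Jb}
\end{align}

Assume this for the moment. The integral over the new line is
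$$
\ll K^{-\sigma}\sum_{\cC,\cC'}J(\cC,\cC')\sup_t|\kappa_{\sigma+it}(r,r')| .
$$
The cells of type $(j,l)$ have distinct values of $r$. Since $\varphi(n_0)\gg n_0/M$, these values satisfy $\sum\varphi(r)\ll2^{-j-l}MKe^M$. Let $W_{j,l}^2$ be the sum of $\varphi(r)\beta^2$ over these cells, so that $\sum W_{j,l}^2=\|w\|^2$. By Lemma \ref{l2}, the cells of two given types contribute $\ll T\,\Gamma\,W_{j,l}W_{j',l'}$, where $\Gamma$ is the factor following $T\Delta\beta\beta'$ in \eqref{Ja} or \eqref{Jb}. We use \eqref{Jb} if $l,l',|j-j'|\le M^3$, and \eqref{Ja} otherwise. For fixed $(j,l)$, the sum of $\Gamma$ over $(j',l')$ is then
$$
\ll M^{-14}+e^{O(M\log M)}2^{-M^2/8}\ll M^{-14}.
$$
The lemma follows by Schur's test.

\emph{Proof of \eqref{Ja}.} Let $\theta_p=p^{(3\sigma-1)/2}$ and $\rho(\prod p^{u_p})=\prod_{u_p\ne0}2\theta_p^{|u_p|}$. For $m\in\cC$ and $n\in\cC'$, formula \eqref{loc} gives
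$$
|\kappa_z(m_0,n_0)|\ll(m_0n_0)^{(1+\sigma)/2}\,2^{-\sigma|j-j'|}\rho(m_0/n_0).
$$
Let $f=\sum_{m\in\cC}|w_m|\sqrt{m_0}\,\chi(m_0)$, define $f'$ likewise, and let $\Theta=\sum_k\rho(k)\chi(k)$. By \eqref{line},
$$
J(\cC,\cC')\ll MT\,2^{\sigma(j+j')/2-\sigma|j-j'|}\;\E\big(\Theta f\overline{f'}\big).
$$
From the Euler product we get $|\Theta|\le\exp\big(4\sum_p\theta_p\Re\chi(p)+O(\log M)\big)$. So $\|\Theta\|_{2M}\le e^{O(M\log M)}$ by \eqref{khin}. Define $q$ by $2/q+1/(2M)=1$. Since $\|f\|_\infty\le(\#\cC)^{1/2}\|f\|_2$, we have
$$
\|f\|_q\le(\#\cC)^{\sigma/4}\|f\|_2\ll2^{\sigma l/4}M^{1/2}\beta,
$$
and similarly for $f'$. H\"older's inequality now gives \eqref{Ja}.

\emph{Proof of \eqref{Jb}.} Here $k$ runs through the smooth numbers. Put $G(k,x)=\sum_{n\in\cC}c_{n_0}(k)h_n(x)$, and define $G'$ likewise. For $\Re z<1$ we have
\begin{equation}\label{smoothid}
\kappa_z(m_0,n_0)=\prod_p(1-p^{z-1})\sum_kc_{m_0}(k)c_{n_0}(k)k^{z-1}.
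\end{equation}
The product and its reciprocal are $O(M)$ when $\Re z\le2\sigma$. Thus \eqref{hls} gives
\begin{equation}\label{Gb}
\sum_kk^{s-1}|\partial_x^aG(k,x)|^2\ll MT^{2a}2^{s(j+l)}\beta^2\qquad(s=\sigma,2\sigma;\ \ a=0,1,2).
\end{equation}
By \eqref{line} and \eqref{smoothid} we have $J(\cC,\cC')\ll M^2\int(1+|t|/T)^\sigma|I(t)|\,dt$, where
$$
I(t)=\sum_kk^{z-1}\int_{1/2}^3(G\overline{G'})(k,x)\,x^{-z}dx=\int_0^\infty\nu(y)y^{z}\frac{dy}y,\qquad
\nu(y)=\frac1y\sum_k(G\overline{G'})\Big(k,\frac ky\Big).
$$
Integrating by parts twice in $x$ and using \eqref{Gb}, we get $I(t)\ll M\Delta\beta\beta'T^2/t^2$. So the range $|t|>TM^{30}$ contributes $\ll TM^{-27}\Delta\beta\beta'$ to $J(\cC,\cC')$.

Next, Lemma \ref{l3} gives $\nu(y)\ll TM^{-100}\beta\beta'$, and \eqref{Gb} gives $\int|\nu(y)|y^{2\sigma}dy/y\ll M\Delta^2\beta\beta'$. By Plancherel's theorem,
$$
\int_{\mathbb{R}}|I(t)|^2dt\ll TM^{-99}(\Delta\beta\beta')^2 .
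$$
By Cauchy--Schwarz, the range $|t|\le TM^{30}$ thus contributes $\ll TM^{-32}\Delta\beta\beta'$. This proves \eqref{Jb}.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{th1}]
We begin with \eqref{var}, where we may assume that $L=\log\Psi$ is large. For $K\in\{1,2,4,\dots\}$ and $j\in\mathbb{Z}$, let $w^{K,j}$ be the restriction of $w$ to those $n\in\cN$ for which $2^{j-1}<K\delta_n\le2^j$. Then
$$
\Phi(w^{K,j})\le2^{-j}K\Psi,\qquad V_{K,j}:=\sum_n|w^{K,j}_n|^2\lambda_n\asymp2^jK^{-1}\|w^{K,j}\|^2 .
$$
With a large constant $C$, we claim that
$$
\frac1{K^2}\sum_{K\le k<2K}\Big|\sum_nw^{K,j}_nc_n(k)\sin(2\pi k\delta_n)\Big|^2\ll V_{K,j}\cdot
\begin{cases}2^j(L+|j|)&\text{if }j\le0,\\ L&\text{if }j>0,\\ (L+j)^{-10}&\text{if }j\ge C(\log L)^4.\end{cases}
$$
The first bound follows from \eqref{ls} on expanding the sine in its Taylor series. For the second, split the $n$ into $O(2^j)$ classes according to $u=\lfloor K\delta_n\rfloor$, and apply Cauchy--Schwarz to the sum over the classes. In each class write
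$$
e(\pm k\delta_n)=e(\pm uk/K)\,e\big(\pm(K\delta_n-u)k/K\big),
$$
expand the last factor in its Taylor series, and use \eqref{ls}. The third bound is Lemma \ref{l4} with $T=2^j$, $M=L+j$ and $b_n=\pm K\delta_n$.

For fixed $j$ we have $\sum_KV_{K,j}\le\sum_{n\in\cN}|w_n|^2\lambda_n$. So \eqref{var} follows from \eqref{pars} and Minkowski's inequality in $j$.

Now consider the blocks $\cN_h=\{n:2^h\le1+\Psi(n)<2^{h+1}\}$, $h\ge0$. Divide $\cN_h$ into $2^h$ pieces $\mathcal P$ according to the value of $\lfloor\Psi(n)\rfloor$. Then $\sum_{n\in\mathcal P}\lambda_n\le2$ for each piece. Let $\cM_h(x)$ be the largest modulus of $\sum w_n(\one_{\cE_n}(x)-\lambda_n)$, taken over the initial segments of $\cN_h$. Such a segment consists of at most $h+1$ dyadic unions $\mathcal I$ of pieces, and a part of one further piece. On that part we take absolute values. Hence
\begin{equation}\label{rm}
\int_\T\cM_h^2\ll(h+1)\sum_{\mathcal I}v(\mathcal I,w)+\sum_{\mathcal P}\bigg(v(\mathcal P,|w|)+\Big(\sum_{n\in\mathcal P}|w_n|\lambda_n\Big)^2\bigg).
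\end{equation}
Every $n\in\cN_h$ lies in $h+1$ of the sets $\mathcal I$. Writing $V_h=\sum_{n\in\cN_h}|w_n|^2\lambda_n$, we deduce from \eqref{var} that
$$
\int_\T\cM_h^2\ll_\varepsilon(h+1)^{3+\varepsilon}V_h,\qquad v(\cN_h,w)\ll_\varepsilon(h+1)^{1+\varepsilon}V_h .
$$
Under \eqref{weyl} it follows that $\sum_h\int\cM_h^2<\infty$ and, by Cauchy--Schwarz, that $\sum_hv(\cN_h,w)^{1/2}<\infty$. So almost everywhere the series of block sums converges and $\cM_h\to0$. Thus $E(x,N)$ converges almost everywhere.

Finally, let $w$ be arbitrary, and let $B(N)$ be the expression inside the $O$ in \eqref{main}. It is non-decreasing and unbounded, and the weights $w_n/B(n)$ satisfy \eqref{weyl}. Kronecker's lemma gives \eqref{main}.
\end{proof}

\section{Proof of Theorem \ref{th2}}

The idea is that a Duffin--Schaeffer system can imitate a family of characters listed in any prescribed order. So we first need an order with large partial sums. Orders for which the maximal partial sum has the largest possible $L^2$ norm were found by Karagulyan \cite{kar} for the trigonometric system and by Lewko \cite{lew} for the Walsh system. We need bounded coefficients and a lower bound on a large set, and we give a direct construction. Put $e_3(a)=e(a/3)$ for $a\in\F_3$.

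Let $\ell$ be a large integer, let $r$ be the least odd integer with $3^r\ge\ell^2$, and put
$$
D=2\ell r(2r+2)^2,\qquad K=\lfloor\ell/(\log\ell)^8\rfloor,\qquad X=X_\ell=K(3D^3)^D .
$$
Then $X_{\ell+1}\ge3X_\ell$ and $\log X\asymp\ell(\log\ell)^4$.

\begin{lemma}\label{l5}
There are an ordering $\preceq$ of $\F_3^D$ and coefficients $|a_k|\le1$ such that
$$
\max_{k'}\Big|\sum_{k\preceq k'}a_ke_3(k\cdot y)\Big|\ge\frac\ell8\,3^{D/2}
$$
for at least half of all $y\in\F_3^D$.
\end{lemma}

\begin{lemma}\label{l6}
Let $g$ be a step function on $\T$ with mean zero and $0<\|g\|_2\le C|\hat g(1)|$. Then there are distinct $v_1,\dots,v_I\in\mathbb{N}^{D+1}$, where $1\le I\le X$, such that
\begin{equation}\label{big}
\max_{m\le I}\Big|\sum_{j\le m}g(\theta+v_j\cdot x)\Big|\ge c\,|\hat g(1)|\,X^{1/2}\frac{(\log X)^{3/2}}{(\log\log X)^{10}}
\end{equation}
on a set of $(\theta,x)\in\T\times\T^{D+1}$ of measure at least $c/\ell$. Here $c>0$ depends only on $C$.
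\end{lemma}

\begin{proof}[Proof of Lemma \ref{l5}]
Let $\F$ be the field with $3^r$ elements, let $m=2r+2$, and let $R$ be the ring of $\ell$-tuples of $m\times m$ matrices over $\F$. Then $R^2\cong\F_3^D$ as a group, and the units form a proportion at least $1-2/\ell$ of $R$. The pairing $\langle a,b\rangle=\sum_j\mathrm{Tr}_{\F/\F_3}\mathrm{tr}(a_jb_j)$ is symmetric and non-degenerate, and $\langle ab,c\rangle=\langle a,bc\rangle$. For $g\in R^\times$ let $\eta(g)$ be the quadratic character of $\prod_j\det g_j$. As $r$ is odd, $-1$ is not a square in $\F$.

For $\xi\in\F_3^\ell$ put $\xi_j=0$ when $j>\ell$. We define an injective affine map $A(\xi)=A_0+\sum_j\xi_jA_j\in R$ as follows. Its $j$-th matrix has ones on the diagonal, the entries
$$
\xi_j,\quad\xi_j+1,\quad1-\xi_{j+1},\quad1+\xi_{j+1},\quad\dots,\quad1-\xi_{j+r},\quad1+\xi_{j+r}
$$
in the positions $(1,2),\dots,(m-1,m),(m,1)$, and zeros elsewhere. The determinant of this matrix is $1$ minus the product of the listed entries. This is $-1$ if $(\xi_j,\dots,\xi_{j+r})=(1,0,\dots,0)$, and $1$ otherwise. So $A(\xi)$ is a unit, and
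$$
\epsilon(\xi):=\eta(A(\xi))=(-1)^{\#\{j:\ (\xi_j,\dots,\xi_{j+r})=(1,0,\dots,0)\}}.
$$

To $(t,g)\in R\times R^\times$ we attach the label $\tau(t)=(\langle t,A_j\rangle)_{1\le j\le\ell}\in\F_3^\ell$ and the function
$$
f_{t,g}(x,y)=\eta(g)\,e_3\big(-\langle t,A_0\rangle+\langle tg,x\rangle+\langle g,y\rangle\big).
$$
These functions are unimodular multiples of distinct characters of $R^2$. We order them lexicographically by their labels, with $0<1<2$, breaking ties arbitrarily. The remaining characters receive the coefficient $0$.

Let $x$ be a unit. In the following sum, the summation over $t$ forces $gx=A(\xi)$. Hence
$$
\sum_{t,g}e_3(-\xi\cdot\tau(t))f_{t,g}(x,y)=u\,3^{D/2}\,\epsilon(\xi)\,e_3(-\xi\cdot s^*),
$$
where $s^*=-\tau(x^{-1}y)$, and where $u=u(x,y)$ has modulus $1$. So the functions with label $s$ add up to
$$
u\,3^{D/2-\ell}\sum_\xi\epsilon(\xi)e_3(\xi\cdot(s-s^*)).
$$
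We sum this over all labels $s$ preceding $s^*$, grouping them by the first position $j$ at which they differ from $s^*$. The result is $u\,3^{D/2}$ times
\begin{equation}\label{hilb}
\sum_{j=1}^\ell\ \sum_{0\le a<s^*_j}3^{-j}\sum_{\xi_{j+1}=\dots=\xi_\ell=0}\epsilon(\xi)\,e_3\big(\xi_j(a-s_j^*)\big).
\end{equation}
In the innermost sum, all but a proportion $\ell3^{-r}\le1/\ell$ of the $\xi$ have no run of $r$ zeros among $\xi_1,\dots,\xi_j$. For these $\xi$, we have $\epsilon(\xi)=-1$ exactly when $\xi$ has last non-zero digit $1$. By symmetry, the terms with $\xi_j=0$ therefore almost cancel, and the summand belonging to $(j,a)$ is
$$
\tfrac13\big(e_3(s_j^*-a)-e_3(a-s_j^*)\big)+O(3^{-j}+1/\ell).
$$
The two main terms for $s^*_j=2$ cancel each other. So \eqref{hilb} equals
$$
\frac{i}{\sqrt3}\,\#\{j:s_j^*=1\}+O(1).
$$
As $y$ varies, $s^*$ is uniformly distributed in $\F_3^\ell$. With probability $1-o(1)$ it has at least $\ell/4$ digits equal to $1$, and the lemma follows.
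\end{proof}

\begin{proof}[Proof of Lemma \ref{l6}]
By Lemma \ref{l5} we can choose $k'(y)\in\F_3^D$ and $|u(y)|\le1$ so that the numbers
$$
\gamma(k)=3^{-D}\sum_yu(y)\one_{k\preceq k'(y)}e_3(k\cdot y)
$$
satisfy $\sum_k|\gamma(k)|\gg\ell\,3^{D/2}$. Let $Q=D^3$, and consider the $X$ integer vectors $v=(v^0,\dots,v^D)$ in $[1,K]\times[1,3Q]^D$. We order them according to $k(v)=(v^1,\dots,v^D)\bmod3$. Write $x\in\T^{D+1}$ as $(x_0,(y+z)/3)$ with $y\in\{0,1,2\}^D$ and $z\in[0,1)^D$. Let $S$ be the set of those $(\theta,x)$ with $0\le x_0\le1/(4K)$, and put
\begin{align*}
\Gamma(v)&=\int_Su(y)\,e\big(-\theta-Q|z|^2/2\big)\one_{k(v)\preceq k'(y)}\,g(\theta+v\cdot x)\,d\theta\,dx\\
&=\hat g(1)\,\gamma(k(v))\int_0^{1/(4K)}e(v^0x_0)\,dx_0\ \prod_{j=1}^D\int_0^1e\Big(\frac{v^jz}3-\frac{Qz^2}2\Big)dz .
\end{align*}
The integral over $x_0$ has modulus at least $1/(8K)$. We compare the $j$-th factor of the product with the Fresnel integral over $\mathbb{R}$, and bound the tails by the first derivative test. This shows that its modulus is
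$$
Q^{-1/2}+O\Big(\frac1{v^j}+\frac1{3Q+1-v^j}\Big).
$$
The sum of these moduli over a residue class modulo $3$ is $Q^{1/2}(1+o(1/D))$. Therefore
$$
\sum_v|\Gamma(v)|\gg|\hat g(1)|\,\ell\,(3Q)^{D/2}=|\hat g(1)|\,\ell\sqrt{X/K}.
$$
We keep only those $v$ for which $\Gamma(v)$ lies in a suitable quadrant, and call them $v_1,\dots,v_I$ in the given order. If $\cM$ denotes the left-hand side of \eqref{big}, then
$$
\int_S\cM\ge\Big|\sum_{j\le I}\Gamma(v_j)\Big|\gg|\hat g(1)|\,\ell\sqrt{X/K}.
$$
The set $S$ has measure $1/(4K)$. So for small $c'>0$, at least half of this integral comes from the set where $\cM\ge c'|\hat g(1)|\ell\sqrt{XK}$.

On the other hand, the functions $g(\theta+v\cdot x)$ are orthogonal, so the Rademacher--Menshov inequality gives $\|\cM\|_2\ll\|g\|_2\sqrt X\log X$. By Cauchy--Schwarz, the set just described has measure $\gg_C\ell^2K^{-1}(\log X)^{-2}\gg1/\ell$. Finally, $\ell\sqrt K\asymp(\log X)^{3/2}(\log\log X)^{-10}$.
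\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{th2}]
We construct $\psi$ and $w$ in consecutive blocks, one for each large $\ell$. For part (i) let $\mathcal D=\{d\le X:\mu(d)=1\}$, and for part (ii) let $\mathcal D=\{1\}$. Put
$$
\Lambda=\sum_{d\in\mathcal D}\frac1{\varphi(d)},\qquad
f(y)=\sum_{d\in\mathcal D}\frac{\#\{b\in\mathbb{Z}:(b,d)=1,\ |y-b/d|<1/4\}}{\varphi(d)},
$$
and $g=f-\int_\T f$. In case (ii) we have $\Lambda=1$. In case (i) we have $\Lambda\asymp\log X$, since for odd squarefree $d\le X/2$ one of $d$ and $2d$ lies in $\mathcal D$. For $k\ne0$,
$$
\hat g(k)=\frac{\sin(\pi k/2)}{\pi k}\sum_{d\in\mathcal D}\frac{c_d(k)}{\varphi(d)} .
$$
So $\hat g(1)=\Lambda/\pi$. Applying \eqref{ls} on dyadic ranges of $k$ gives $\|g\|_2\ll\Lambda$. Let $v_1,\dots,v_I$ be the vectors provided by Lemma \ref{l6}.

\emph{The moduli.} Let $J\ge2$ be an integer, and let $U$ be an integer which is large in terms of $\ell$ and $J$. The numbers $h_j=v_j\cdot(U,U^2,\dots,U^{D+1})$ are distinct. Put
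$$
H=\max_jh_j,\qquad B=H!,\qquad z_{I+1}=H,\qquad z_j=z_{j+1}^{J^3},\qquad\Pi=B\prod_{H<p\le z_1}p .
$$
Then $H\ge2X$ and $\ln\Pi\asymp z_1$. By the Chinese remainder theorem there is an $A\in(\Pi,2\Pi]$ such that
$$
A\equiv1\pmod B,\qquad A\equiv-Bh_j\pmod p\quad\text{for }z_{j+1}<p\le z_j,\ 1\le j\le I .
$$
Let $M_j=A+Bh_j$, so that $A\le M_j\le2A$. No prime up to $H$ divides $M_j$, while all prime factors of $M_j-M_{j'}$ are at most $H$ when $j\ne j'$. So the $M_j$ are pairwise coprime. Consequently the primes up to $z_1$ which divide $M_j$ are exactly those in $(z_{j+1},z_j]$.

Let $b$ be a uniformly random residue modulo $M_j$. By Mertens' theorem, the probability that $(b,M_j)\le z_j^{1/J}$ is $O(1/J)$. Also
$$
\E\ln(b,M_j)\le\sum_{p\mid M_j}\frac{\ln p}{p-1}\ll\ln z_j+\frac{\ln M_j}{z_1}\ll\ln z_j .
$$
By Markov's inequality we conclude that $(b,M_j)$ lies in $\mathcal S_j=(z_j^{1/J},z_j^J]$ with probability $1-O(1/J)$.

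\emph{The block.} For $j\le I$, for $d\in\mathcal D$ and for each divisor $s\in\mathcal S_j$ of $M_j$, we put
$$
n=\frac{dM_j}{s},\qquad\psi(n)=\frac{n}{4M_j}=\frac{d}{4s}\le\frac14,\qquad w_n=\frac1{\varphi(d)} .
$$
(Spreading $\psi$ over the divisors of an integer with many prime factors is the device behind the counterexample in \cite{ds}.) The $n$ belonging to $j$ lie in $[Az_j^{-J},2XAz_j^{-1/J})$. Since $z_j^{1/J}\ge2Xz_{j+1}^J$, these intervals are disjoint and occur in the order of increasing $j$. All the $n$ are distinct, because $d$ is the part of $n$ composed of primes up to $H$. For large $U$ they lie beyond the earlier blocks. At all integers not used in any block we put $\psi(n)=0$ and $w_n=1$.

The function $f(M_jx)$ is a weighted count of the fractions $b/(dM_j)$ with $(b,d)=1$ which lie within $1/(4M_j)$ of $x$. Those with $(b,M_j)=s$ are precisely the reduced fractions with denominator $dM_j/s$. Hence
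$$
\sum_{n\text{ belonging to }j}w_n\one_{\cE_n}(x)=f(M_jx)-\rho_j(x),\qquad\rho_j\ge0,\qquad\int_\T\rho_j\ll X/J .
$$
We choose $J$ so large that $\sum_j\int\rho_j\le\ell^{-2}$. By the first Borel--Cantelli lemma, almost every $x$ satisfies $\sum_j\rho_j(x)\le1$ for all large $\ell$. For such $x$ and $\ell$, each of the sums $\sum_{j\le m}g(M_jx)$ differs by at most $2$ from a difference $E(x,N')-E(x,N)$. Here $N$ is the integer just before the $\ell$-th block, and $N'$ lies in that block.

\emph{Large values.} Let $\mathcal A_\ell$ be the set of those $x\in\T$ for which the point
$$
(Ax,\,BUx,\,\dots,\,BU^{D+1}x)\in\T\times\T^{D+1}
$$
satisfies \eqref{big}. At this point the sums in \eqref{big} are $\sum_{j\le m}g(M_jx)$. As $U\to\infty$, the ratios of consecutive terms of $1,BU,\dots,BU^{D+1},A$ tend to infinity. By Weyl's criterion, the joint distribution of $x$ and the above point tends to the uniform distribution. The sets involved are Jordan measurable, because $g$ is a step function. So we can choose $U$ such that, with $\lambda$ the Lebesgue measure,
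$$
\lambda(\mathcal A_\ell)\gg1/\ell,\qquad\lambda(\mathcal A_\ell\cap\mathcal A_{\ell'})\le\lambda(\mathcal A_\ell)\lambda(\mathcal A_{\ell'})+2^{-\ell}\quad(\ell'<\ell).
$$
As $\sum\lambda(\mathcal A_\ell)=\infty$, the second Borel--Cantelli lemma \cite[Lemma 2.3]{harman} gives
$$
\lambda\Big(\limsup_\ell\mathcal A_\ell\Big)\ge\limsup_{L\to\infty}\frac{\big(\sum_{\ell\le L}\lambda(\mathcal A_\ell)\big)^2}{\sum_{\ell,\ell'\le L}\lambda(\mathcal A_\ell\cap\mathcal A_{\ell'})}=1 .
$$
Thus for almost every $x$ there are infinitely many $\ell$ such that some $N$, in or just before the $\ell$-th block, satisfies
$$
|E(x,N)|\gg\Lambda X^{1/2}(\log X)^{3/2}(\log\log X)^{-10}.
$$
Each index $j$ contributes at most $\Lambda$ to $V$, and between $1/4$ and $X^2$ to $\Psi$. So $\Psi$ tends to infinity. Since $X_\ell$ grows geometrically, we also have $V(N)\ll\Lambda X$ and $\Psi(N)\ll X^3$. Part (i) follows from $\Lambda\asymp\log X$. In case (ii) we have $\Lambda=1$, $w_n=1$ and $V=1+\Psi$, which gives part (ii).
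\end{proof}

\section{Proof of Theorem \ref{th3}}

Let $h\ge1$ and $\cN\subset\cN_h$. Let $v_\tau$ be the variance \eqref{pars} formed with $\tau\psi$ and $w_n=1$. The substitution $\xi=2^{-sh}k$ gives
$$
\int_0^12^{sh}v_{2^{-sh}}\,ds\ll\frac1h\int_0^\infty\sum_{\xi\le k\le2^h\xi}\frac1k\Big|\sum_{n\in\cN}c_n(k)\sin(2\pi\xi\delta_n)\Big|^2\frac{d\xi}{\xi^2}.
$$
Restrict the inner sum to $2^{j-1}<\xi\delta_n\le2^j$. Then \eqref{ls} applies with $K=\xi$ and $\Phi=2^{h+1+|j|}\xi$, and it shows that the integral on the right is $\ll(h+|j|)2^{-|j|}\sum_{n\in\cN}\lambda_n$. By Minkowski's inequality in $j$,
$$
\int_0^12^{sh}v_{2^{-sh}}\,ds\ll\sum_{n\in\cN}\lambda_n .
$$
Let $\cM_{h,s}$ be the maximal function $\cM_h$ formed with $\psi_s$, keeping the blocks and pieces of $\psi$. Then \eqref{rm} gives
$$
\int_0^1\int_\T2^{sh}\cM_{h,s}(x)^2\,dx\,ds\ll h^22^h .
$$
So $\sum_hh^{-3-\varepsilon}2^{(s-1)h}\cM_{h,s}(x)^2$ converges for almost all $(s,x)$. For such pairs $\cM_{h,s}(x)=O(2^{(1-s)h/2}h^{3/2+\varepsilon})$. For large $h$ and $N\in\cN_h$ we have $\Psi_s(N)\asymp_s2^{(1-s)h}$. Summing over the blocks proves the theorem.\qed

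\medskip

It is instructive to set these arguments beside the earlier ones. In \cite{bhhv,almtz} an upper bound for the overlap of two sets $\cE_m$ and $\cE_n$ is averaged over downscaled copies of $\psi$. One favourable scale is then selected, and the mass lost in passing to that scale has to be paid for by extra divergence. Identity \eqref{key} is also an average over scales, but it is exact and includes the upscaled copies. Because $\zeta$ is negative on $(0,1)$, it says that reduced fractions are negatively correlated on average. A variance is non-negative at every scale, so no single scale can carry a large excess. Hence no scale needs to be selected, and the GCD graphs of \cite{km,kmy} are not required. (The derivative of $\kappa_z$ at $z=0$ occurs in a related variance computation of Beker \cite{beker}.)

In the square of our error term, one logarithm comes from the number of relevant scales, two come from the maximal inequality \eqref{rm}, and one comes from summing over the blocks. Theorem \ref{th2} shows that all four losses can occur at once.

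\end{document}
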